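\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\E{\mathbb E}\def\PP{\mathbb P}
\def\cL{\mathcal L}\def\cK{\mathcal K}\def\cI{\mathcal I}\def\cX{\mathcal X}
\def\cR{\mathcal R}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cV{\mathcal V}
\def\cE{\mathcal E}\def\cS{\mathcal S}
\def\eps{\varepsilon}\def\indc{{\bf 1}}
\def\tin{{\rm in}}\def\tout{{\rm out}}\def\good{{\rm good}}\def\bad{{\rm bad}}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Hard spheres on polynomial time scales]
{From hard spheres to linear hydrodynamics on polynomial time scales: a shadowing approach}
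\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ hard spheres on the torus in any dimension $d\ge2$. For every $K$, we prove that the linear response around equilibrium follows the linearized Boltzmann equation up to time $N^K$, with an error which is a negative power of $N$. Earlier results stop after a power of $\log\log N$ mean free times. We deduce the acoustic equations for all volume fractions bounded by a negative power of $N$, and the Stokes-Fourier equations for Knudsen numbers as small as $N^{-\gamma_d}$. The dynamics is deterministic, but we show by shadowing that its correlations are almost unchanged by polynomially small random kicks. Collisions amplify these kicks, and this allows us to stop the collision expansion after $O(\log N)$ particles, whatever the length of the past.
\end{abstract}

\maketitle

\section{Introduction and statement of the result}

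To go from Newton's laws to fluid mechanics through kinetic theory, as Hilbert proposed, one has to follow a gas for many mean free times. If the Knudsen number is $1/\alpha$, sound waves appear after $\alpha$ collisions per particle and viscous effects after $\alpha^2$. For $N$ hard spheres of diameter $\eps$, Lanford \cite{La} derived the Boltzmann equation for a fraction of one mean free time. In the same range, van Beijeren, Lanford, Lebowitz and Spohn \cite{BLLS} obtained the linearized equation for equilibrium time correlations. Building on their work on a tagged particle \cite{BGS1}, Bodineau, Gallagher and Saint-Raymond \cite{BGS2} reached arbitrary kinetic times for the linearized equation in dimension $2$. Their main theorem bounds the $L^2$ error on $[0,T]$ by
\begin{equation}\label{old}
\frac{T^2e^{C\alpha^2}}{\sqrt{\log\log N}}\,,
\end{equation}
which gives the fluid limits for $\alpha\ll\sqrt{\log\log\log N}$.

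The same authors and Simonella \cite{BGSS1} then treated $d\ge3$ by duality, with a weak error of order $(\alpha T)^{3/2}(\log\log N)^{-1/4}$; see \cite[Theorem 2.1]{BGSS2}, and \cite{LB} for another proof. Deng, Hani and Ma \cite{DHM1,DHM2} derived the nonlinear equation for long times. On the torus their error is $\eps^\theta$, provided that $\max(1,\alpha)\max(1,T)\ll(\log|\log\eps|)^{1/2}$. Recent extensions concern short range potentials \cite{DJW}, for times up to order $\log|\log\eps|$, and fluctuations out of equilibrium on fixed time intervals \cite{OAI}.

In all these works the number of mean free times is at most a power of $\log\log N$. A more serious obstacle lies further on: after about $\log N$ mean free times, the collision history of one particle is expected to involve all the others. In this paper we pass both thresholds in the linearized setting.

\subsection{Setting of the problem}

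\subsubsection{The model}
We consider $N$ spheres of diameter $\eps$ in the unit torus $\T^d$, $d\ge2$. Their states are $z_i=(x_i,v_i)$, and $Z=(z_1,\dots,z_N)$. They move freely between collisions. When two of them touch, with $x_*=x+\eps\omega$, their velocities become
\begin{equation}\label{scatt}
v'=v-((v-v_*)\cdot\omega)\,\omega,\qquad v_*'=v_*+((v-v_*)\cdot\omega)\,\omega .
\end{equation}
The flow $Z_t$ is defined almost everywhere \cite{Al}. It preserves the Gibbs measure $\PP$, whose density $M_N$ is proportional to $\prod_iM(v_i)\prod_{i<j}\indc_{|x_i-x_j|>\eps}$, where $M(v)=(2\pi)^{-d/2}e^{-|v|^2/2}$. Other temperatures reduce to this one by scaling. We set
$$
\alpha:=N\eps^{d-1},\qquad a:=N\eps^d=\alpha\eps .
$$
Up to constants, $\alpha$ is the inverse mean free path and $a$ is the volume fraction.

\subsubsection{Initial data and the limiting equation}
We write $L^2_M=L^2(M\,dxdv)$. As in \cite{BGS2}, let $f_N$ solve the Liouville equation with datum
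$$
f_{N,0}=M_NF,\qquad F(Z):=\sum_{i=1}^Ng_0(z_i),\qquad \int g_0M\,dxdv=0 .
$$
We write its first marginal as $f_N^{(1)}(t)=Mg_N(t)$. Equivalently, $g_N$ describes the equilibrium time correlations:
\begin{equation}\label{cov}
\int g_N(t)\,h\,M\,dxdv=\frac1N\,\E\Big[F(Z_0)\sum_{i=1}^Nh(z_i(t))\Big].
\end{equation}
Let $g_\alpha$ be the solution, with datum $g_0$, of the linearized Boltzmann equation
\begin{equation}\label{lb}
\begin{aligned}
&(\partial_t+v\cdot\nabla_x)g_\alpha=-\alpha\cL g_\alpha,\\
&\cL g(v)=\int\big(g(v)+g(v_*)-g(v')-g(v'_*)\big)((v-v_*)\cdot\omega)_+M(v_*)\,dv_*d\omega .
\end{aligned}
\end{equation}
The collision frequency $\nu(v)=\int((v-v_*)\cdot\omega)_+M(v_*)dv_*d\omega$ is comparable to $1+|v|$. We denote by $\Pi$ the orthogonal projection of $L^2(Mdv)$ on $\ker\cL$, which is spanned by $1$, $v$ and $|v|^2$.

\subsection{Statement of the results}

\subsubsection{Low density limit}

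\begin{Thm}\label{main}
Let $d\ge2$ and $K\ge1$. There are $c,C,N_0>0$, depending only on $d$ and $K$, with the following property. Assume that $N\ge N_0$, $\alpha\ge1$ and $a\le N^{-1/K}$. Then for every mean free $g_0\in W^{1,\infty}(\T^d\times\R^d)$ and every $t\in[0,N^K]$,
\begin{equation}\label{mainest}
\|g_N(t)-g_\alpha(t)\|_{L^2_M}\le C\,a^{c}\,\big(1+\min(t,\alpha)\big)\,\|g_0\|_{W^{1,\infty}} .
\end{equation}
Moreover $\|g_N(t)\|_{L^2_M}\le2\|g_0\|_{L^2_M}$ for all $t$ and all mean free $g_0\in L^2_M$.
\end{Thm}

The left-hand side of \eqref{mainest} dominates the norm $\|f_N^{(1)}-Mg_\alpha\|_{L^2}$ estimated in \eqref{old}. For fixed $\alpha$ we have $a\sim N^{-1/(d-1)}$, so the error is a negative power of $N$, uniformly on $[0,N^K]$.

The factor $\min(t,\alpha)$ should not be removable. Formally, the speed of sound of the gas differs from that of \eqref{lb} by an amount of order $a$, and sound waves live for a time of order $\alpha$. We do not prove such a lower bound, and our exponent $c$ is far from the expected value $1$.

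\subsubsection{Hydrodynamic limits}

\begin{Cor}\label{acoustic}
Let $g_0=\rho_0+u_0\cdot v+\frac12\theta_0(|v|^2-d)\in L^2_M$ be mean free. Let $N\to\infty$ and $\alpha\to\infty$, with $N\eps^d\le N^{-\gamma}$ for some fixed $\gamma>0$. Then $g_N(t)$ converges in $L^2_M$, locally uniformly in $t$, to $\rho+u\cdot v+\frac12\theta(|v|^2-d)$, where
$$
\partial_t\rho+\nabla\cdot u=0,\qquad\partial_tu+\nabla(\rho+\theta)=0,\qquad\partial_t\theta+\tfrac2d\nabla\cdot u=0 .
$$
\end{Cor}

\begin{Cor}\label{stokes}
There is $\gamma_d>0$ with the following property. Let $g_0=u_0\cdot v+\frac12\theta_0(|v|^2-d-2)\in L^2_M$ be mean free, with $\nabla\cdot u_0=0$. Let $N\to\infty$ and $\alpha\to\infty$, with $\alpha\le N^{\gamma_d}$. Then $g_N(\alpha t)$ converges in $L^2_M$, locally uniformly in $t$, to $u\cdot v+\frac12\theta(|v|^2-d-2)$, where
$$
\partial_tu=\mu_{\cL}\Delta u,\qquad\nabla\cdot u=0,\qquad\partial_t\theta=\kappa_{\cL}\Delta\theta ,
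$$
and $\mu_\cL,\kappa_\cL$ are the viscosity and heat conductivity associated with $\cL$.
\end{Cor}

Both statements are classical with $g_\alpha$ in place of $g_N$; see \cite[Appendix A]{BGS2}. By the last bound of Theorem \ref{main} and density, it suffices to compare $g_N$ and $g_\alpha$ for data in $W^{1,\infty}$. For Corollary \ref{acoustic} we take $K=\max(1,1/\gamma)$. For Corollary \ref{stokes}, note that $\alpha\le N^{1/(2d)}$ implies $a\le N^{-1/(2d)}$, and take $K=2d$ and $\gamma_d=\min(c,1)/(4d)$.

\section{Strategy of the proof}

We keep from \cite{BGS2} the $L^2$ bound given by the invariant measure and the use of centered correlations. From \cite{BGSS1} we take the idea of expanding the test function, with stopping rules, and of bounding the stopped terms by the Cauchy-Schwarz inequality. Two ingredients are added.
\begin{itemize}
\item The correlation \eqref{cov} is almost unchanged if the velocities receive tiny random kicks. This rests on the monotonicity of the linearized billiard flow, a basic tool in the ergodic theory of hard balls \cite{SC,LW}. Shadowing is a classical way to study random perturbations of hyperbolic systems \cite{Ki}; here no uniform hyperbolicity is needed.
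\item A kick destroys every term of the expansion which contains a certain finite chain of scatterings. The terms without a chain have an $L^2$ norm which decays exponentially in the number of particles.
\end{itemize}
Weak noise has long been added to Hamiltonian models to obtain hydrodynamic limits \cite{OVY}. For us the noise is only a device of the proof.

\subsection{Kinetic units and parameters}
From now on we multiply lengths and times by $\alpha$. The torus then has side $\alpha\ge1$, the spheres have diameter $a$ and density $a^{1-d}$, and the factor $\alpha$ disappears from \eqref{lb}. We have $\max(\alpha,1/a)\le N\le a^{-K}$, and times are at most $N^{K+1}$. We assume that $\|g_0\|_{W^{1,\infty}}\le1$ and that $N$ is large.

Constants $C_d$ depend only on $d$, while $C$ and $c$ may also depend on $K$. We put $\ell=\log(1/a)$ and fix the following parameters, in this order.
\begin{enumerate}
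\item The number of particles $n=2\lfloor c_0\ell\rfloor$. The letter $\Lambda$ stands for any quantity of the form $C_d^n\ell^C$. Finitely many of these occur, and we choose $c_0=c_0(d)$ so that all of them are at most $a^{-1/100}$.
\item The distance $r=a^{1/2}$ and the speeds $R=\ell^2$ and $R_0=C_d\sqrt{\log N}$, with $\int_{|v|>R_0}\nu^4Mdv\le N^{-5}$.
\item The size $\delta\le a^3$ of the kicks, a negative power of $N$ given by Proposition \ref{shadow}, and an integer $J=J(d,K)$ such that $a^{J-1}\le\delta$.
\item Two constants $\tau_1\le1/10$ and $c_1\le1/20$, given by Proposition \ref{large}.
\item The exponent $\kappa=c_1/(10d)$ and the time step $\tau=\tau_1/\lceil a^{-\kappa}\rceil$.
\end{enumerate}

\subsection{The consistency estimate}
For $\xi\in(2\pi/\alpha)\Z^d$, let $\hat g_N(u,v)$ be the Fourier coefficient of $g_N(u)$ at frequency $\xi$, and let $L_\xi=-i\xi\cdot v-\cL$. We write $\|\cdot\|$ for the norm of $L^2(Mdv)$. The defect in the linearized equation is
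$$
\Gamma(s,s'):=\hat g_N(s')-\hat g_N(s)-\int_s^{s'}L_\xi\,\hat g_N(u)\,du .
$$

\begin{Prop}\label{consist}
If $|\xi|\le2\pi a^{-\kappa}$, $s\in\tau\N$, $s\le N^{K+1}$ and $s'\in[s,s+\tau]$, then
$$
\|\nu\,\Gamma(s,s')\|\le a^{c_1/2},\qquad\|\Pi\,\Gamma(s,s')\|\le a^{c_1/2}|\xi| .
$$
\end{Prop}

The point is that these bounds do not deteriorate as $s$ grows. We now fix $\xi,s,s'$ and a test function
\begin{equation}\label{test}
h(z)=e^{-i\xi\cdot x}b(v),\qquad|b|\le\indc_E,\qquad E\subset\{|v|\le R_0\},\qquad p:=\int_EM\,dv .
\end{equation}
We shall only look back to the time $s_-:=\max(0,s-\tau\lceil\ell^2/\tau\rceil)$. The multiples of $\tau$ cut $[s_-,s']$ into intervals, which we call \emph{windows}.

\subsection{Random kicks}
A \emph{kick} rotates each velocity $v_i$, in the plane of the first two coordinates, by an angle $\theta_i\in[-\delta,\delta]$. It preserves the speeds and the measure $\PP$.

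\begin{Prop}\label{shadow}
There is $K'=K'(d,K)$ such that the following holds if $\delta\le N^{-K'}$. Let $t\le N^{K+2}$, and let $\tilde Z_t$ be the hard sphere evolution with at most $N$ prescribed kicks in $(0,t]$. If $H=\sum_ie^{-i\xi\cdot x_i}b(v_i)$, with $|\xi|\le N$ and any $b$ such that $\|b\|\le N^2$, then
$$
\big|\E[F(Z_0)H(Z_t)]-\E[F(Z_0)H(\tilde Z_t)]\big|\le N^{-10}.
$$
\end{Prop}

We insert a kick at each multiple of $\tau_1$ in $(s_-,s]$, with independent angles uniform in $[-\delta,\delta]$. The sequence $\theta$ of the angles of a particle is treated as part of its state, $z=(x,v,\theta)$, and is not modified by collisions. With this convention the kicked dynamics is deterministic and preserves $\PP$. Except in Section \ref{secshadow}, we denote it again by $Z_u$.

\subsection{Centered observables and the dual hierarchy}
Let $\mu(dz)=a^{1-d}dx\,M(v)dv\,d\theta$, where $d\theta$ is the law of the angles; its total mass is $N$. For functions of finite sets of particles we put
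$$
\int f\,d\lambda=\sum_{k\ge0}\frac1{k!}\int f(\{z_1,\dots,z_k\})\,d\mu^{\otimes k},\qquad\|f\|_*=\sup_{B\ne\emptyset}\int|f(B\cup A)|\,\lambda(dA).
$$
The norms $\|f\|_q$ are those of $L^q(\lambda)$. Note that $|f(B)|\le\|f\|_*$ for $B\ne\emptyset$. The centered observable associated with $f$ is
$$
If(Z)=\sum_{A\subset Z}\check f(A),\qquad\check f(A)=\int(-1)^{|B|}f(A\cup B)\,\lambda(dB).
$$
The particles of $B$ will be called \emph{ghosts}. The binomial formula gives
\begin{equation}\label{moebius}
\int\check f(B\cup A)\,\lambda(dA)=f(B).
\end{equation}
We call $f$ \emph{admissible} if $f(A)=0$ unless $1\le|A|\le2n$ and the spheres of $A$ do not overlap.

For a pair $P=\{z,z_*\}$ in contact, $x_*=x+a\omega$, define the flux measures
$$
\sigma_z^{\tin}(dz_*)=((v-v_*)\cdot\omega)_+M(v_*)\,dv_*d\omega d\theta_*,\qquad\sigma^\tin(dP)=\tfrac12\,\mu(dz)\,\sigma_z^\tin(dz_*).
$$
Define $\sigma^\tout_z$ and $\sigma^\tout$ in the same way with the negative part. The scattering map $P\mapsto P'=\{z',z'_*\}$ exchanges $\sigma^\tin$ and $\sigma^\tout$. For a further set of particles $Y$, let
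$$
\Delta f(P,Y)=\sum_{y\in P'}f(Y\cup y)-\sum_{y\in P}f(Y\cup y),
$$
and let $\Sigma f(P,Y)$ be the sum of the same four terms with plus signs. We also set $\nu(A)=\sum_{z\in A}\nu(v)$ and, with $Y=A\setminus z$,
$$
\cK f(A)=\sum_{z\in A}\int\big(f(Y\cup z')+f(Y\cup z_*')-f(Y\cup z_*)\big)\,\sigma_z^\tin(dz_*).
$$
Finally, for a function $\beta_u(P,Y)$, the centered collision count on a window is
\begin{equation}\label{count}
\begin{aligned}
\cI^\tin\beta={}&\sum_{\text{collisions }(u,P)}I[\beta_u(P,\cdot)](Z_u\setminus P)\\
&-\int du\sum_{z\in Z_u}\int\sigma_z^\tin(dz_*)\,I[\beta_u(\{z,z_*\},\cdot)](Z_u\setminus z)\\
&+\int du\int\sigma^\tin(dP)\,I[\beta_u(P,\cdot)](Z_u),
\end{aligned}
\end{equation}
where $P$ is the incoming pair. The count $\cI^\tout\beta$ is defined likewise with outgoing pairs.

\begin{Lem}\label{identity}
Let $f_u$ be bounded and admissible, and let it vanish when a speed exceeds $R$. Assume that between contacts it is Lipschitz along the free flow, with bounded derivative $Df$. Let $f^\tin$ and $f^\tout$ be its values at incoming and outgoing contacts. Then on a window $(u_1,u_2)$, almost surely,
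$$
\big[If_u(Z_u)\big]_{u_1}^{u_2}=\int_{u_1}^{u_2}I[(D-\nu+\cK)f_u](Z_u)\,du+\cI^\tin(\Delta f-f^\tin)+\cI^\tout(f^\tout).
$$
\end{Lem}

\begin{proof}
The free flow preserves $\lambda$, so we may let the ghosts move freely. Between the collisions of $Z_u$, the quantity $f_u(A\cup B)$ has derivative $Df$. It also jumps by $-f^\tin$ or $+f^\tout$ when a pair containing a ghost starts or stops overlapping. After integration over the ghosts, these jumps give the last two terms of \eqref{count} in $\cI^\tout(f^\tout)-\cI^\tin(f^\tin)$.

Next, we have
$$
If(Y\cup P)=If(Y)+\sum_{z\in P}I[f(z\cup\cdot)](Y)+I[f(P\cup\cdot)](Y).
$$
So at a collision, $If$ jumps by $I[\Delta f(P,\cdot)+f^\tout(P',\cdot)-f^\tin(P,\cdot)](Z_u\setminus P)$. It remains to identify the last two terms of $\cI^\tin(\Delta f)$. Since $\int\Delta f(P,Y)\,\sigma^\tin(dP)=0$ for every $Y$, the third term vanishes and the second one equals $-\int I[(\cK-\nu)f]\,du$.
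\end{proof}

\subsection{The pruning procedure}
The quantity to be estimated is $N^{-1}\E[F(Z_0)\cR]$, where
\begin{equation}\label{defR}
\cR:=\big[Ih(Z_u)\big]_s^{s'}-\int_s^{s'}I[(v\cdot\nabla_x-\nu+\cK)h](Z_u)\,du=\cI^\tin(\Delta h).
\end{equation}
We cancel this collision count by observables with more particles. Two definitions are needed.

\begin{Def}
A contact $(P,Y)$ is \emph{good} if $|Y|+2\le2n$, all speeds in $P\cup P'\cup Y$ are at most $R$, and all pairs of $P\cup Y$ other than $P$ are at distance more than $r$. Otherwise it is \emph{bad}. We split $\cK=\cK^\good+\cK^\bad$ accordingly.
\end{Def}

Let $e$ be the first basis vector, $\eta$ a small absolute constant, and $\tau_2=\tau_1/(4J)$.

\begin{Def}\label{defchain}
The particles $z_0,\dots,z_J$ form a \emph{chain} if there are times $0=t_0<\dots<t_J$ with $t_j-t_{j-1}\in[\tau_2,2\tau_2]$, unit vectors $\omega_j$, and a broken line $x(\cdot)$ with $x(0)=x_0$ and velocity $w_j$ after time $t_j$, such that $w_0=v_0$ and, for $1\le j\le J$,
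$$
x_j+t_jv_j=x(t_j)+a\omega_j,\qquad w_j=w_{j-1}-((w_{j-1}-v_j)\cdot\omega_j)\,\omega_j,
$$
with $w_{j-1}$, $-v_j$ and $\omega_j$ all within $\eta$ of $(-1)^{j-1}e$.
\end{Def}

In words, $z_0$ is about to bounce back and forth, almost head on, against $z_1,\dots,z_J$.

We now define an admissible function $\psi_u$, for $u\in[s_-,s']$, which vanishes on singletons. Write $\Psi_u=\psi_u+h\indc_{[s,s']}(u)$. We set $\psi_{s'}=0$ and solve, backward in time on each window,
\begin{equation}\label{hier}
D\psi=\nu\psi,\qquad\psi^\tin=\indc_\good\,\Delta\Psi .
\end{equation}
At each $u\in\tau\N\cap(s_-,s]$ we remove two pieces:
$$
\psi_u^{\rm large}=\psi_{u^+}\indc_{|A|>n},\qquad
\psi_u^{\rm chain}=\psi_{u^+}\indc_{|A|\le n}\,\indc_{A\text{ contains a chain}}\,\indc_{u\in\tau_1\N}.
$$
The function $\psi_{u^-}$ is what remains, composed with the kick if $u\in\tau_1\N$.

This determines $\psi$ by induction on $|A|$. If the free flow with kicks, started from $A$ at time $u$, has its first contact $(P,Y)$ at time $u+t\le s'$, then
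\begin{equation}\label{rec}
|\psi_u(A)|\le e^{-\nu(A)t}\,\indc_\good\,\Sigma|\Psi_{u+t}|(P,Y).
\end{equation}
If there is no such contact, $\psi_u(A)=0$.

\subsection{Decomposition of the remainder}
For a window $(u_1,u_2)$, set
\begin{equation}\label{X1}
\cX_{u_1}:=\big[I\psi_u(Z_u)\big]_{u_1}^{u_2}-\int_{u_1}^{u_2}I[\cK^\good\psi_u](Z_u)\,du+\cR\,\indc_{u_1=s}.
\end{equation}
By Lemma \ref{identity}, \eqref{defR} and \eqref{hier}, this is also
\begin{equation}\label{X2}
\cX_{u_1}=\int_{u_1}^{u_2}I[\cK^\bad\psi_u](Z_u)\,du+\cI^\tin(\indc_\bad\Delta\Psi)+\cI^\tout(\psi^\tout).
\end{equation}
Summing \eqref{X1} over the windows gives the exact decomposition
\begin{equation}\label{decomp}
\begin{aligned}
\cR={}&\sum_u\cX_u+\int_{s_-}^{s'}I[\cK^\good\psi_u](Z_u)\,du\\
&+\sum_uI\psi_u^{\rm chain}(Z_{u^+})+\sum_uI\psi_u^{\rm large}(Z_{u^+})+I\psi_{s_-}(Z_{s_-}).
\end{aligned}
\end{equation}

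Section \ref{secshadow} proves Proposition \ref{shadow}, and Section \ref{secstatic} contains the variance bounds. The first two terms of \eqref{decomp} are estimated in Section \ref{secrec} and the next two in Section \ref{secchain}. The proof is completed in Section \ref{secend}.

\section{Shadowing of the kicked dynamics}\label{secshadow}

We prove Proposition \ref{shadow}. To most trajectories we associate a nearby kicked trajectory with the same initial positions and the same final velocities.

Let $\varrho=N^{-2K-100}$. Choose times $0=t_0<\dots<t_m=t$, containing the kick times, with steps at most $\varrho$ and $m\le2N^{K+2}/\varrho$. Let $\Phi_k$ be the hard sphere flow during step $k$, and write $Z^k=(X^k,V^k)$ for the unkicked configuration at time $t_k$.

\medskip
{\bf Step 1.} {\it Regular trajectories.}
Call a pair close if its distance is at most $a+10\ell\varrho$. Let $\cG$ be the set of initial data such that, at every time $t_k$:
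\begin{itemize}
\item all speeds are at most $\ell$, and there is at most one close pair;
\item a close pair has distance at least $a+\varrho^2$, and radial relative velocity at least $\varrho^{1/2}$ in modulus.
\end{itemize}
The marginals of $\PP$ of order at most $4$ are bounded by twice the product measure (see \eqref{rho}). By invariance, the conditions fail at a given time with probability at most $CN^4\ell^2\varrho^{3/2}$. Hence $\PP(\cG^c)\le N^{-40}$.

Take $Z^0\in\cG$, and start step $k$ from any point within $\varrho^4$ of $Z^k$. Only the close pair can collide. Under the free flow its radial velocity varies by $O(\ell^2\varrho/a)\ll\varrho^{1/2}$, so its distance is monotone until a collision and increases afterwards. There are therefore two cases. Either no point of this ball has a collision. Or every point has exactly one, with normal speed at least $\varrho^{1/2}/2$, at a time at least $\varrho^2/(8\ell)$ from both ends of the step. By the implicit function theorem, $\Phi_k$ is smooth on the ball and its first two derivatives are bounded by $\varrho^{-C}$.

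\medskip
{\bf Step 2.} {\it The linearized boundary value problem.}
Near $\mathbf Z=(Z^0,\dots,Z^m)$, consider the map
$$
\cF(\mathbf Z)=\big(X^0,\ (Z^{k+1}-\Phi_k(Z^k))_{k<m},\ V^m\big).
$$
We claim that
\begin{equation}\label{inverse}
\|D\cF(\mathbf Z)^{-1}\|\le\varrho^{-C}.
\end{equation}
Take a variation $\dot{\mathbf Z}$ and extend it within each step by the linearized flow. This gives a function $(\dot X(u),\dot V(u))$ on $[0,t]$. Let $S=\sup(|\dot X|+|\dot V|)$, and let $\mathsf e$ be the sum of the norms of the components of $D\cF\,\dot{\mathbf Z}$. During free flight, $Q=\dot X\cdot\dot V$ has derivative $|\dot V|^2$.

At a collision, only the relative coordinates $(x,w)$ of the pair are affected, with $x=a\omega$ and $w\cdot\omega<0$. Let $O$ be the reflection across $\omega^\perp$, and put $y=\dot x-w\,(\dot x\cdot\omega)/(w\cdot\omega)$. Differentiating \eqref{scatt} gives
$$
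\dot x'=O\dot x,\qquad\dot w'=O\dot w-\tfrac2a\big((w\cdot y)\,\omega+(w\cdot\omega)\,y\big),
$$
so that $\dot x'\cdot\dot w'=\dot x\cdot\dot w+\frac2a|w\cdot\omega||y|^2$. Thus $|\dot X|$ is unchanged, $Q$ does not decrease, and $|\dot V|$ changes by at most $\varrho^{-C}|\dot X|$.

The values of $Q$ at times $0$ and $t$, and its jumps at the times $t_k$, have total size at most $2S\mathsf e$. Hence
$$
\int_0^t|\dot V|^2\le2S\mathsf e,\qquad\sup|\dot X|\le\mathsf e+\sqrt{2tS\mathsf e}.
$$
Starting from the final time, we also get $\sup|\dot V|\le\mathsf e+m\varrho^{-C}\sup|\dot X|$. So $S\le\varrho^{-C}(\mathsf e+\sqrt{S\mathsf e})$, which implies \eqref{inverse}.

\medskip
{\bf Step 3.} {\it Change of variables.}
Define $\tilde\cF$ like $\cF$, with $\Phi_k$ followed by the kick at time $t_{k+1}$ when there is one. Then $\tilde\cF-\cF$ is $O(\delta\varrho^{-C})$ in $C^1$ near $\mathbf Z$. We take $\delta$ smaller than a large power of $\varrho$.

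By \eqref{inverse}, the bound on second derivatives and the contraction principle, both maps are injective on a ball of radius $\varrho^{C}$ around $\mathbf Z$. Moreover this ball contains a point $\tilde{\mathbf Z}$ with
$$
\tilde\cF(\tilde{\mathbf Z})=\cF(\mathbf Z),\qquad|\tilde{\mathbf Z}-\mathbf Z|\le\delta\varrho^{-C}.
$$
It is a kicked trajectory with $\tilde X^0=X^0$ and $\tilde V^m=V^m$. Put $\cS(Z^0)=\tilde Z^0$.

The map $\cS$ is injective on $\cG$. Indeed, two points with the same image have trajectories within $2\delta\varrho^{-C}$ of each other and the same value of $\cF$. Locally, $\cS$ is the map $Z^0\mapsto(X^0,V^m)$ followed by the inverse of its kicked analogue. Block elimination shows that the Jacobian of $Z^0\mapsto(X^0,V^m)$ has modulus $|\det D\cF|$. Therefore, by \eqref{inverse},
$$
|\det D\cS|=\frac{|\det D\cF(\mathbf Z)|}{|\det D\tilde\cF(\tilde{\mathbf Z})|}=1+O(\delta\varrho^{-C}).
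$$
The ratio of the Gibbs densities at $Z^0$ and $\tilde Z^0$ is also $1+O(\delta\varrho^{-C})$. In particular $\PP(\cS\cG)\ge1-2N^{-40}$.

We now change variables by $\cS$ in the kicked expectation restricted to $\cS\cG$. The function $F$ is Lipschitz, $H$ is smooth in the positions, and the final velocities agree. So we obtain the unkicked expectation restricted to $\cG$, up to $O(\delta\varrho^{-C})$. The complements of $\cG$ and $\cS\cG$ contribute $O(N^{-16})$, because $|F|\le N$, $\|H\|_{L^2(\PP)}\le N^3$, and both dynamics preserve $\PP$. This proves Proposition \ref{shadow}.\qed

\section{$L^2$ bounds at equilibrium}\label{secstatic}

\subsection{Static estimates}
Define the correlation function $\rho$ by $\E\sum_{A\subset Z}f(A)=\int f\rho\,d\lambda$. A given ball of radius $a$ contains the center of one of the spheres with probability at most $C_da$, and the same is true with fewer than $N$ spheres. Comparing partition functions, and using $1/N\le a$, we get
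\begin{equation}\label{rho}
\rho(A)=\big(1+O(n^2a)\big)\indc_{A\text{ does not overlap}}\qquad\text{for }|A|\le8n .
\end{equation}
By stationarity and the flux formula,
\begin{equation}\label{flux}
\E\sum_{\text{collisions }(u,P)}\ \sum_{Y\subset Z_u\setminus P}\beta_u(P,Y)=\int\beta_u(P,Y)\rho(P\cup Y)\,du\,\sigma^\tin(dP)\lambda(dY).
\end{equation}

Let $\E_i$ be the expectation conditional on all particles but $z_i$. The next lemma is a standard consequence of Dobrushin's condition (see \cite{Wu}); we recall the argument.

\begin{Lem}\label{poincare}
For $G\in L^2(\PP)$, we have $\Var G\le2\sum_i\E|G-\E_iG|^2$. If $G$ is $1$-Lipschitz for the Hamming distance and $W$ is bounded, then $|\Cov(G,W)|\le2\sum_i\E|W-\E_iW|$. The same holds with fewer than $N$ spheres.
\end{Lem}

\begin{proof}
Let $T_t$ be the reversible semigroup generated by $\sum_i(\E_i-1)$. Moving one sphere changes the conditional law of another by at most $C_da/N$ in total variation. Couple the updates of two copies optimally. Their mean Hamming distance then decays at rate at least $1-C_da\ge\frac12$, so $T_t$ contracts Lipschitz constants by $e^{-t/2}$. Bounded functions are Lipschitz and dense, hence the spectral gap is at least $\frac12$. The second bound follows from
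$$
\Cov(G,W)=\int_0^\infty\sum_i\E\big[(T_tG-\E_iT_tG)(W-\E_iW)\big]dt.\qedhere
$$
\end{proof}

In particular $\Var\sum_ig(z_i)\le2N\|g\|_{L^2_M}^2$ for any $g$. With \eqref{cov}, this gives the last assertion of Theorem \ref{main}. Since $\E F=0$, it also gives, for any random variable $G$,
\begin{equation}\label{CS}
N^{-1}|\E[F(Z_0)G]|\le(2\Var G/N)^{1/2}.
\end{equation}

\begin{Lem}\label{static}
If $f$ is admissible, then
\begin{align}
\Var If&\le4n\|f\|_2^2+\Lambda a\|f\|_*\|f\|_1,\label{var}\\
\E\sum_{z\in Z}\Big(\sum_{z\in A\subset Z}|\check f(A)|\Big)^j&\le\Lambda\|f\|_*^{j-1}\|f\|_1\qquad(1\le j\le4),\label{mom}\\
\Big|\E[F\,If]-\int g_0(z)f(\{z\})\,\mu(dz)\Big|&\le\Lambda a\|f\|_1.\label{init}
\end{align}
\end{Lem}

It is essential that the first term of \eqref{var} contains no factor $C^n$.

\begin{proof}
The function $\check f$ vanishes on overlapping sets, and satisfies $\|\check f\|_1\le4^n\|f\|_1$ and $\|\check f\|_*\le4^n\|f\|_*$.

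To prove \eqref{mom}, expand the power as a sum over $A_1,\dots,A_j$. For $i\ge2$, the set $A_i$ meets the union of the previous ones in a nonempty subset, for which there are at most $2^{6n}$ choices. By \eqref{rho}, integrating the other particles of $A_j,\dots,A_2$ in turn costs $\|\check f\|_*$ each time. The last integration gives $\|\check f\|_1$.

For \eqref{var}, Lemma \ref{poincare} gives
$$
\begin{aligned}
\Var If&\le2\,\E\sum_{z\in Z}|If(Z)-If(Z\setminus z)|^2\\
&=2\int|B|\,\check f(B\cup A)\,\overline{\check f(B\cup A')}\,\rho(B\cup A\cup A')\,\lambda(dB)\lambda(dA)\lambda(dA').
\end{aligned}
$$
If $\rho$ is replaced by $1$, this equals $2\int|B||f(B)|^2d\lambda$ by \eqref{moebius}. The term $O(n^2a)$ in \eqref{rho} contributes at most $\Lambda a\|f\|_*\|f\|_1$. There remains the case where some $z\in A'$ overlaps a sphere of $A$. We integrate first over $A'\setminus z$, at a cost $\|\check f\|_*$, and then over $z$, which lies in a set of $\mu$-measure at most $C_dna$. This gives the same bound.

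For \eqref{init}, condition on $k\le2n$ particles forming a set $A$. The others follow the Gibbs measure of $N-k$ spheres, conditioned on $W=1$, where $W$ is the indicator that none of them overlaps $A$. Under that Gibbs measure the sum of the $g_0(z_i)$ is centered, $\E W\ge\frac12$, and $\sum_i\E|W-\E_iW|\le C_dka$. So Lemma \ref{poincare} gives $\E[F\mid A]=\sum_{z\in A}g_0(z)+O(ka)$. We conclude with \eqref{rho} and \eqref{moebius}.
\end{proof}

\subsection{Functionals of the trajectory on one window}
Lemma \ref{static} does not apply to the collision counts in \eqref{X2}. We shall combine the two expressions of $\cX$: \eqref{X2} has a small mean, and \eqref{X1} has controlled higher moments.

A \emph{local decomposition} of a functional is an identity $\cX=\sum_{A\subset\{1,\dots,N\}}\cX(A)$, where $\cX(A)$ depends only on the trajectories, during the window, of the particles with labels in $A$. Its \emph{local sums} are $S_i=\sum_{A\ni i}|\cX(A)|$.

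\begin{Lem}\label{window}
Assume that $\cX$ has two local decompositions, with local sums $S_i$ and $S_i'$. Assume that
$$
\E\sum_iS_i\le\mathsf S,\qquad\E\sum_i\big((S_i')^3+(S_i')^4\big)\le\mathsf S',\qquad\mathsf S,\mathsf S'\le N^2 .
$$
Then $\Var\cX\le C(\mathsf S\mathsf S')^{1/2}+N^{-20}$.
\end{Lem}

\begin{proof}
Let $Z$ be the configuration at the beginning of the window. Given $Z$, draw independent points $z_j^\circ$, each from the conditional law of $z_j$ given the other particles. Let $Z^j$ be $Z$ with $z_j$ replaced by $z_j^\circ$. The pair $(Z,Z^j)$ is exchangeable. Let $D_j$ be the set of labels whose trajectories differ in the evolutions of $Z$ and $Z^j$.

\medskip
{\bf Step 1.} {\it The sets $D_j$ are small.}
Consider the $2N$ points $z_i,z_i^\circ$. Say that two disjoint sets of points interact if they have non-overlapping subsets whose hard sphere evolutions, run separately, come within distance $a$ of each other during the window. Start from singletons and merge interacting sets as long as possible. Call the final sets \emph{blocks}. Any non-overlapping configuration made of these points evolves independently on each block.

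Call a set \emph{bound} if it can be produced by such mergers, and consider only speeds at most $\ell$. Take two sets with $k$ points in total and translate one of them. The translations which make them interact lie in a bounded number of tubes of radius $a$ and length $O(\ell\tau)$. They form a fraction at most $C(k)(\ell\tau+a)/N$ of the torus. By induction, the bound sets of $k$ points have $\mu^{\otimes k}$-measure at most $C(k)N(\ell\tau+a)^{k-1}$.

Any $k$ of our points have joint density at most $C(k)$ with respect to $(\mu/N)^{\otimes k}$. If some block has more than $m$ points, there is a bound set with between $m+1$ and $2m$ points. Since $\tau\le a^\kappa$, we can choose $m=m(d,K)$ such that the event
\begin{equation}\label{Omega}
\Omega=\{\text{all speeds are at most $\ell$ and all blocks have at most $m$ points}\}
\end{equation}
satisfies $\PP(\Omega^c)\le N^{-400}$.

If $i\in D_j$, the block of $z_i$ contains $z_j$ or $z_j^\circ$. So on $\Omega$ we have $|D_j|\le2m$, and each label belongs to at most $m$ of the sets $D_j$.

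\medskip
{\bf Step 2.} {\it Interpolation.}
Put $G_j=|\cX(Z)-\cX(Z^j)|$, so that $\Var\cX\le\sum_j\E G_j^2$ by Lemma \ref{poincare}. We have
$$
G_j\le\sum_{i\in D_j}S_i(Z)+\sum_{i\in D_j}S_i(Z^j),
$$
and the same bound with $S'$. Use the latter together with exchangeability. Step 1 applies on $\Omega$, and H\"older's inequality with the fourth moment applies on $\Omega^c$. We get $\sum_j\E G_j^3\le C\mathsf S'+N^{-80}$.

By exchangeability again, at the cost of a factor $2$ we may compute $\E G_j^2$ on the event where the first sum above is the larger one. Therefore
$$
\sum_j\E G_j^2\le2\sum_j\E\Big[\indc_\Omega\Big(2\sum_{i\in D_j}S_i(Z)\Big)^{1/2}G_j^{3/2}\Big]+2\sum_j\E\big[\indc_{\Omega^c}G_j^2\big].
$$
The Cauchy-Schwarz inequality and Step 1 bound the first term by $C\mathsf S^{1/2}(\mathsf S'+N^{-80})^{1/2}$. By H\"older's inequality, the second one is at most $N^{-100}$.
\end{proof}

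\section{Control of the hierarchy and of recollisions}\label{secrec}

\subsection{A bound with some particles fixed}

\begin{Lem}\label{size}
For all $u$, we have $\|\psi_u\|_*\le\Lambda$.
\end{Lem}

\begin{proof}
Fix $\cE\ge0$. Consider $k\ge1$ fixed particles and $j$ further particles, called free, with $k+j\le2n$. Integrate $|\Psi_u|$ over the positions of the free particles, with the measure $a^{1-d}dx$ for each. Let $\cV_{k,j}$ be the supremum of the result over $u$ and all remaining variables, under the constraint that the free velocities satisfy $\sum|v|^2\le\cE$. We have $\cV_{1,0}\le1$. For $k+j\ge2$, we apply \eqref{rec} and distinguish two cases.

Suppose the first contact involves two fixed particles. Its time then does not depend on the free positions. This case contributes at most $4\cV_{k-1,j}$.

Otherwise it involves a free particle $z_*$ and some other particle $z$. We replace $x_*$ by the time and the normal of the contact, which turns $a^{1-d}dx_*$ into a measure bounded by $(|v|+|v_*|)\,dt\,d\omega$. In each of the four terms of $\Sigma$, the particle which is kept is counted as fixed if $z$ is fixed. If $z$ is free, it is counted as free, and its position is a translate of that of $z$. The energy of the free particles does not increase. The time integral gives $1/\nu(A)$, and
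$$
\frac1{\nu(A)}\sum_{z_*\text{ free}}\ \sum_{z\in A}(|v|+|v_*|)\le C_d\sum_{z_*\text{ free}}(1+|v_*|)\le C_d(n+\cE).
$$

Thus $\cV_{k,j}\le4\cV_{k-1,j}+C_d(n+\cE)\cV_{k,j-1}$, where the first term is absent if $k=1$ and the second if $j=0$. It follows that $\cV_{k,j}\le C_d^n(n+\cE)^j$. Finally $(n+\cE)^j/j!\le4^je^{(n+\cE)/4}$, and the Gaussian integral of this bound over the free velocities is at most $C_d^n$.
\end{proof}

\subsection{The branching process}\label{branching}
Let $q\in\{1,2\}$. We define a Markov process running backward in time. Its particles follow the free flow with kicks. Each particle $z$ branches in two ways:
\begin{itemize}
\item with intensity $\frac q2\sigma_z^\tin(dz_*)$, it is replaced by $P=\{z,z_*\}$;
\item with intensity $\frac q2\sigma_z^\tout(dz_*)$, it is replaced by $P=\{z,z_*\}'$.
\end{itemize}
The total rate is $q\nu(v)$, and $P$ is incoming in both cases. The process is killed at a bad branching, at a \emph{recollision} (two of its particles reach distance $a$), and by the pruning rules.

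Start the process from the measure $\beta_u(P,Y)\,du\,\sigma^\tin(dP)\lambda(dY)$, with $\beta\ge0$, and let $\varphi_u\,d\lambda$ be its distribution at time $u$. For any function $G$, the definition of $\lambda$ gives
\begin{equation}\label{sym}
\begin{aligned}
\int G\,\Sigma\varphi\,d\sigma^\tin d\lambda=\int\lambda(dA)\,\varphi(A)\sum_{z\in A}\Big(&\int G(\{z,z_*\},A\setminus z)\,\sigma_z^\tin(dz_*)\\
&+\int G(\{z,z_*\}',A\setminus z)\,\sigma_z^\tout(dz_*)\Big).
\end{aligned}
\end{equation}
So the flux of branchings has density $\frac q2\Sigma\varphi$. Hence $\varphi$ is the solution, pruned like $\psi$, of
\begin{equation}\label{kolm}
D\varphi=q\nu\varphi,\qquad\varphi^\tin=\indc_\good\big(\tfrac q2\Sigma\varphi+\beta\big).
\end{equation}
The flux of $\varphi^\tout$ is the mass lost by recollisions.

The source $\beta^0=\indc_{[s,s']}\Sigma|h|$ has mass at most $\ell^CNp$. By \eqref{sym}, it describes one branching of a particle with speed at most $R_0$. Let $\varphi^1$ correspond to $q=1$ and $\beta=\beta^0$. Comparing \eqref{hier} with \eqref{kolm}, by induction on $|A|$, gives
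\begin{equation}\label{L1}
|\psi_u|\le4^n\varphi_u^1,\qquad\text{hence}\qquad\|\psi_u\|_1\le\Lambda Np .
\end{equation}

\subsection{Geometric estimates}
All the kicks together change the velocity and the position of a free particle of speed at most $R$ by at most $\ell^C\delta\le a^2$. They play no further role in this section.

\begin{Lem}\label{aim}
Let $|v|\le R$, $|w|\le R$, and let $x_0$ be a point of the torus. Let $y$ be one of the vectors $v_*$, $v'$, $v'_*$, $v_*-v$, $v'_*-v'$. Under $\sigma_z^\tin$ or $\sigma_z^\tout$, each of the following events has measure at most $\ell^Ca^{1/4}$:
\begin{enumerate}
\item[(i)] $|y-w|\le a^{1/4}$;
\item[(ii)] $|y|\le2R$, and $t(y-w)$ is within $4a$ of $x_0$ for some $t$ with $r/(4R)\le|t|\le2\ell^2$.
\end{enumerate}
\end{Lem}

\begin{proof}
For fixed $\omega$, the vectors $v_*$, $v_*-v$ and $v'_*-v'$ are isometric images of $v_*$. Their densities are therefore at most $CR$. The vectors $v'-v$ and $v'_*-v$ are the components of $v_*-v$ along $\omega$ and across $\omega$. In polar coordinates, their densities at a point $\zeta$ are at most $C|\zeta|^{2-d}$ and $CR|\zeta|^{-1}$. In all cases, $\{y\in S\}$ has measure at most $\ell^C|S|^{1/d}$. This proves (i).

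In (ii), $y-w$ lies within $16Ra/r$ of the line spanned by one of at most $\ell^C$ lifts of $x_0$ to $\R^d$. So $|S|\le\ell^Ca^{(d-1)/2}$, and we use $(d-1)/(2d)\ge1/4$.
\end{proof}

\begin{Lem}\label{recoll}
We have
$$
\int\indc_\bad\,\Sigma|\Psi|\,du\,d\sigma^\tin d\lambda+\int|\psi^\tout|\,du\,d\sigma^\tout d\lambda+\int\|\cK^\bad\psi_u\|_1du\le\Lambda a^{1/4}Np .
$$
\end{Lem}

\begin{proof}
The third term is at most twice the first. By \eqref{L1}, it suffices to prove the following: for $q=1$, the process is killed by a bad branching or a recollision with probability at most $\ell^Ca^{1/4}$. The initial branching is counted with the others. While the process is alive, there are at most $2n$ branchings and their total rate is at most $\ell^C$.

A branching produces one new velocity, or two in the case of scattering. Call it \emph{exceptional} if one of the following holds:
\begin{itemize}
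\item $|v_*|>\ell$, or $|(v-v_*)\cdot\omega|\le a$;
\item some pair of particles involving a new velocity has relative speed at most $a^{1/4}$;
\item some such pair, followed backward along straight lines, comes within $2a$ after a time between $r/(4R)$ and $2\ell^2$.
\end{itemize}
As long as all the $|v_*|$ are at most $\ell$, the energy is at most $R_0^2+2n\ell^2\le R^2$, so no speed exceeds $R$. By Lemma \ref{aim}, an exceptional branching occurs with probability at most $\ell^Ca^{1/4}$.

Stop the process at the first exceptional or bad branching. There is no recollision before that time. Indeed, consider a pair and the last branching which renewed one of its velocities. At that branching the pair was either at distance more than $r$, or was $P$ itself and separating with normal speed more than $a$. This excludes a contact during the next $r/(4R)$ units of time. The third condition excludes it afterwards.

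Before the stopping time, each pair spends a time at most $Ca^{1/4}$ at distance less than $2r$, for each free flight and each of the $\ell^C$ relevant periodic images. So the probability of a branching at a time when two particles are within $2r$ is at most $\ell^Ca^{1/4}$.

Any other branching can only be bad because of the number of particles. This requires at least $n$ branchings in one window, which has probability at most $\ell^C\tau^{-1}(\ell^C\tau)^n\le a$.
\end{proof}

The next lemma says that the support of $\psi$ is thin in each velocity.

\begin{Lem}\label{thin}
For all $u$, $Y$ and $z$, with $\sigma_z=\sigma_z^\tin$ or $\sigma_z^\tout$,
$$
\int\indc_\good\sum_{y\in\{z_*,z',z'_*\}}|\psi_u(Y\cup y)|\,\sigma_z(dz_*)\le\Lambda a^{1/4}.
$$
\end{Lem}

\begin{proof}
Suppose that $\psi_u(Y\cup y)\ne0$, and iterate \eqref{rec}. We obtain a forward history in which each contact replaces a pair by one of four possible particles, until a single particle is left. In particular $y$ has a contact. Since $Y\cup y$ comes from a good contact, this happens after a time at least $r/(4R)$.

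Until then, the history involves only $Y$ and is determined by fewer than $2n$ choices among four. So the partner of $y$ follows, up to an error $a$, one of at most $\Lambda$ uniform motions, which depend only on $u$ and $Y$. The position of $y$ is within $a$ of that of $z$. We conclude with Lemma \ref{aim} (ii) and $|\psi|\le\Lambda$.
\end{proof}

\subsection{The first two error terms}

\begin{Prop}\label{firsttwo}
For every window and every time $u$, respectively,
$$
\Var\cX\le\Lambda a^{1/8}Np+N^{-20},\qquad\Var I[\cK^\good\psi_u]\le\Lambda a^{1/4}Np .
$$
\end{Prop}

\begin{proof}
The function $\cK^\good\psi_u$ is admissible, and it is bounded by $\Lambda a^{1/4}$ by Lemma \ref{thin}. The operator $\cK^\good$ multiplies the norms $\|\cdot\|_1$ and $\|\cdot\|_*$ by at most $CnR$. Indeed $\nu\le CR$ at a good contact, and when $z$ is integrated, each of $z_*,z',z_*'$ has distribution $\nu\mu$. The second bound now follows from \eqref{var}, \eqref{L1} and Lemma \ref{size}.

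For the first bound, expand each $I$ in \eqref{X2} and \eqref{X1} as a sum over subsets of particles. This gives two local decompositions of $\cX$. For \eqref{X2}, the relations \eqref{rho}, \eqref{flux} and Lemma \ref{recoll} give $\mathsf S\le\Lambda a^{1/4}Np$.

For \eqref{X1}, the terms containing $\psi$ contribute at most $\Lambda Np$ to $\mathsf S'$, by \eqref{mom} and stationarity. The terms of $\cR$ in \eqref{defR} satisfy the same bound. Indeed $\tau|\xi|\le C$, and H\"older's inequality gives $\int|(\cK-\nu)h|^jd\mu\le\ell^CNp$ for $j=3,4$. We conclude with Lemma \ref{window}.
\end{proof}

\section{Chains and large collision trees}\label{secchain}

\subsection{A kick destroys a chain}

\begin{Lem}\label{unstable}
Fix $z_0,\dots,z_J$, and rotate $v_0$ by an angle $\theta\in[-\delta,\delta]$. The set of angles for which the result is a chain has diameter at most $Ca^J$.
\end{Lem}

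\begin{proof}
Consider two such angles, and mark the second chain with tildes. Both chains stay within $3\tau_1<\frac12$ of $x_0$, so we may work in $\R^d$. Extend the $j$-th segments of the two broken lines to affine functions of time. Let $y_j(t)$ be their difference, and let $\zeta_j=\tilde w_j-w_j$ be its slope. We prove by induction that
\begin{equation}\label{cone}
|\zeta_j\cdot e|\le\tfrac12|\zeta_j|,\qquad|y_j(t_j)|\le11a|\zeta_j| .
\end{equation}
For $j=0$ we have $y_0(0)=0$, and $\zeta_0$ is orthogonal to $w_0+\tilde w_0$, which is close to $2e$.

Assume \eqref{cone} at rank $j-1$, and put $y=y_{j-1}(t_j)$. Then $|y|\ge\frac12\tau_2|\zeta_{j-1}|$ and $|y\cdot e|\le\frac23|y|$. Let $\chi=\tilde\omega_j-\omega_j$. Since both normals are unit vectors, $|\chi\cdot e|\le C\eta|\chi|$. Subtracting the two contact conditions gives
$$
y=-(\tilde t_j-t_j)(\tilde w_{j-1}-v_j)-a\chi .
$$
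The vector $\tilde w_{j-1}-v_j$ is within $2\eta$ of $\pm2e$. Projecting orthogonally to it, we get $|y|\le2a|\chi|$, and then $|\tilde t_j-t_j|\le3a|\chi|$. In particular $|\zeta_{j-1}|\le4a|\chi|/\tau_2$.

Subtracting the two scattering relations now gives
$$
\zeta_j=-2\chi+O\big((\eta+a/\tau_2)|\chi|\big).
$$
So $|\zeta_j|\ge|\chi|$, and the first part of \eqref{cone} holds. The second part follows from $|y_j(t_j)|\le|y|+3|\tilde t_j-t_j|$.

We have also shown that $|\zeta_{j-1}|\le(4a/\tau_2)|\zeta_j|$. Hence $|\tilde\theta-\theta|\le2|\zeta_0|\le C(4a/\tau_2)^J$.
\end{proof}

\begin{Prop}\label{chain}
At each kick time $u$, we have
$$N^{-1}\big|\E[F(Z_0)\,I\psi_u^{\rm chain}(Z_{u^+})]\big|\le\Lambda(ap)^{1/2}.$$
\end{Prop}

\begin{proof}
Let $f$ be $\psi_u^{\rm chain}$ composed with the kick at time $u$, and averaged over the angles of this kick. These angles are independent of the initial configuration and of all the other angles. So the expectation equals $\E[F(Z_0)\,If(Z_{u^-})]$.

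Averaging does not increase the norms, so $\|f\|_*\le\Lambda$ and $\|f\|_1\le\Lambda Np$. By Lemma \ref{unstable}, a given set of at most $n$ particles contains a chain after the kick with probability at most $Cn^{J+1}a^J/\delta\le\ell^Ca$. Hence $|f|\le\Lambda a$, and $\|f\|_2^2\le\Lambda aNp$. We conclude with \eqref{var} and \eqref{CS}.
\end{proof}

\subsection{Large trees contain a chain}
The bound \eqref{L1} loses a factor $2$ at each branching, and is useless here. The square of $\psi$ behaves better. It is damped at rate $2\nu$, which exactly balances the four terms of $\Sigma$.

\begin{Prop}\label{large}
There are constants $\tau_1\le1/10$ and $c_1\le1/20$, depending on $d$ and $K$ but not on $\tau$, such that $\Var I\psi_u^{\rm large}\le a^{2c_1}Np$ for every $u$.
\end{Prop}

\begin{proof}
{\bf Step 1.} {\it Reduction to the process with $q=2$.}
We have $D|\psi|^2=2\nu|\psi|^2$. Expanding the square in \eqref{hier},
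$$
|\psi^\tin|^2\le\indc_\good\big(\Sigma|\psi|^2+4\beta^0+\beta'\big),\qquad
\beta'=\indc_\good\sum_{y\ne y'\in P\cup P'}|\psi(Y\cup y)||\psi(Y\cup y')| .
$$
By \eqref{sym}, Lemma \ref{thin} and \eqref{L1}, the source $\beta'$ has mass at most $\Lambda a^{1/4}Np$. So $|\psi|^2$ is dominated by the solution of \eqref{kolm} with $q=2$ and source $4\beta^0+\beta'$. It follows that
\begin{equation}\label{L2large}
\|\psi_u^{\rm large}\|_2^2\le\big(\ell^C\pi+\Lambda a^{1/4}\big)Np,
\end{equation}
where $\pi$ is the probability that the process started from $\beta^0$ is killed for having more than $n$ particles.

\medskip
{\bf Step 2.} {\it The population cannot double quickly.}
To bound $\pi$, we run the process without killing, with kicks at all multiples of $\tau_1$ up to $s$. Each branching adds $|v_*|^2$ to the energy, and the conditional density of $v_*$ is at most $C_d(1+|v_*|)M(v_*)$. Also $R_0^2\le Cn$. By the exponential Markov inequality, there is $C_1$ such that, with probability at least $1-e^{-n}$, the energy stays below $C_1n$ as long as there are at most $n$ particles. The total branching rate is then at most $C_2n$.

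Let $u_0$ be the time at which the population reaches $n/2$. Let $u_1$ be the largest multiple of $\tau_1$ below $u_0$, and put $u_2=u_1-\tau_1$. Choose $\tau_1$ so small that a Poisson variable of mean $2C_2\tau_1n$ exceeds $n/2$ with probability at most $e^{-n}$. Then, outside an event of probability $2e^{-n}$, the population is at most $n$ down to time $u_2$, and at time $u_1$ at least $n/4$ particles satisfy $|v|^2\le4C_1$.

\medskip
{\bf Step 3.} {\it Creation of a chain.}
Given the state at time $u_1$, these particles have independent progenies. We claim that each progeny contains a chain at time $u_2^+$ with probability at least some $\pi_0=\pi_0(d,K)>0$. It suffices to prescribe the following events, and no other branching in the progeny.
\begin{itemize}
\item During $[u_2+\tau_1/2,u_1]$, a branching without scattering creates a particle with velocity close to $(-1)^Je$.
\item For $j=J,\dots,1$, this particle branches with scattering at time $u_2+t_j$, where the $t_j$ are as in Definition \ref{defchain}. Both $v_*$ and $\omega$ are close to $(-1)^{j-1}e$.
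\end{itemize}
For the exact values, each scattering exchanges the velocities $e$ and $-e$, and we obtain a chain. By continuity this remains true in neighborhoods whose size depends only on $J$ and $\eta$. All the speeds involved are bounded, so the claim follows.

If there is a chain at time $u_2^+$ and at most $n$ particles until then, the process is not killed for being large. Hence $\pi\le2e^{-n}+(1-\pi_0)^{n/4}$. Since $n=2\lfloor c_0\ell\rfloor$, this is a positive power of $a$. We conclude with \eqref{L2large} and \eqref{var}.
\end{proof}

\section{End of the proof of Theorem \ref{main}, and open problems}\label{secend}

\subsection{Proof of Proposition \ref{consist}}

{\bf Step 1.} {\it Test functions of the form \eqref{test}.}
We first bound the last term of \eqref{decomp}. If $s_-=0$, we use \eqref{init} and the fact that $\psi$ vanishes on singletons. This gives $N^{-1}|\E[F\,I\psi_0]|\le\Lambda ap$.

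If $s_->0$, a process which is still alive has branched at most $2n$ times during a time $\ell^2$. This has probability at most $e^{-c\ell^2}$. So $\|\psi_{s_-}\|_1\le\Lambda e^{-c\ell^2}Np$, and \eqref{var} gives $\Var I\psi_{s_-}\le aNp$.

There are at most $C\ell^2a^{-\kappa}$ windows. Propositions \ref{firsttwo}, \ref{chain} and \ref{large}, together with \eqref{CS}, therefore give
$$
N^{-1}|\E[F(Z_0)\cR]|\le\ell^Ca^{c_1-\kappa}p^{1/2}+N^{-9}.
$$
We apply Proposition \ref{shadow} to each term of \eqref{defR}. Up to a factor $2$, the same bound then holds for the dynamics without kicks.

It remains to replace $(\nu-\cK)h$ by $\cL h$. They differ only by the shift $a\omega$ in the position of $z_*$. By the Cauchy-Schwarz inequality, the error is at most $2a|\xi|\,\|\nu^{1/2}\hat g_N\|\,\|\nu^{1/2}b\|$. Since $\|\hat g_N\|\le2$ and $|\hat g_N|\le N$, we have $\|\nu^{1/2}\hat g_N\|\le C\ell$. Thus
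\begin{equation}\label{weak}
\Big|\int\Gamma\,b\,M\,dv\Big|\le\ell^Ca^{c_1-\kappa}p^{1/2}+N^{-8}.
\end{equation}

\medskip
{\bf Step 2.} {\it The $L^2$ bound.}
We have the pointwise bound $|\Gamma|\le CN\nu$. So $\|\nu\Gamma\indc_{|v|>R_0}\|\le a$, by the choice of $R_0$. Now let $b$ be supported in $\{|v|\le R_0\}$, with $\|b\|=1$. The part of $b$ where $|b|>N^4$ has $L^1(Mdv)$ norm at most $N^{-4}$, and contributes at most $N^{-2}$ to $\int\Gamma bM$. We split the rest into the level set $\{|b|\le1\}$ and $O(\ell)$ dyadic level sets, and apply \eqref{weak} to each piece. This gives
$$
\|\nu\Gamma\|\le\ell^Ca^{c_1-\kappa}\le a^{c_1/2}.
$$

\medskip
{\bf Step 3.} {\it Collision invariants.}
Let $b$ be $1$, $|v|^2$ or a component of $v$, and let $h=e^{-i\xi\cdot x}b$. No kicks are used in this step. Since $\cL b=0$, we have $\int\Gamma bM=N^{-1}\E[F(Z_0)\cX]$, where
$$
\cX=\Big[\sum_ih(z_i)\Big]_s^{s'}-\int_s^{s'}\sum_iv_i\cdot\nabla_xh(z_i)\,du=\sum_{\rm collisions}\Delta h .
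$$
This vanishes if $\xi=0$. Otherwise we apply Lemma \ref{window} to $\cX/|\xi|$.

Since $|\Delta h|\le a|\xi||b(v_*')-b(v_*)|$, the decomposition into collisions has $\mathsf S\le CaN$, by \eqref{flux}.

For the second decomposition, we group the particles into the connected components of the collision graph of the window. Whether a set is such a component can be read from its own trajectories, so this decomposition is local. Let $A$ be a component, $x_0$ the initial position of one of its particles, and $\cE_A=1+\sum_{i\in A}|v_i|^2$. The sum of $b$ over $A$ is conserved. We may therefore replace $e^{-i\xi\cdot x}$ by $e^{-i\xi\cdot x}-e^{-i\xi\cdot x_0}$ in the first expression of $\cX$. The particles of $A$ stay within $C|A|\cE_A^{1/2}$ of $x_0$, so $A$ contributes at most $C|\xi||A|^2\cE_A^{3/2}$. On the event \eqref{Omega}, $|A|\le m$ and $\cE_A\le C\ell^2$. Its complement is negligible, by the Cauchy-Schwarz inequality and the Gaussian moments of the velocities. Hence $\mathsf S'\le\ell^CN$.

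By Lemma \ref{window} and \eqref{CS}, $\|\Pi\Gamma\|\le\ell^Ca^{1/4}|\xi|$. This completes the proof of Proposition \ref{consist}.\qed

\subsection{Proof of Theorem \ref{main}}
We use two classical facts on the linearized operator. The first is the coercivity estimate $\int\bar g\,\cL g\,Mdv\ge c\|\nu^{1/2}(1-\Pi)g\|^2$, together with the bound $\|\cL g\|\le C\|\nu g\|$; see \cite[Appendix A]{BGS2}. The second is the decay of each Fourier mode, which is established in the proof of \cite[Theorem 1.1]{Du}:
\begin{equation}\label{hypo}
\|e^{uL_\xi}\|\le Ce^{-\gamma_\xi u},\qquad\gamma_\xi=c\min(1,|\xi|^2).
\end{equation}

If $\partial_ug=L_\xi g$, coercivity gives
$$
\partial_u\|(1-\Pi)g\|^2\le-c\|(1-\Pi)g\|^2+C|\xi|^2\|g\|^2 .
$$
We integrate this inequality using \eqref{hypo}, and take adjoints, noting that $L_\xi^*=L_{-\xi}$. After decreasing the constant in $\gamma_\xi$, we obtain
$$
\|e^{uL_\xi}(1-\Pi)\|\le C\big(e^{-cu}+|\xi|e^{-\gamma_\xi u}\big).
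$$
Consequently, if $\|G\|\le Ca^{c_1/2}$ and $\|\Pi G\|\le Ca^{c_1/2}|\xi|$, then
\begin{equation}\label{source}
\|e^{uL_\xi}G\|\le Ca^{c_1/2}\big(e^{-cu}+|\xi|e^{-\gamma_\xi u}\big).
\end{equation}

Let $\xi=2\pi k/\alpha$, with $k\in\Z^d$ and $|k|\le a^{-\kappa}$. Duhamel's formula, applied to $\hat g_N-\Gamma(s,\cdot)$, gives
$$
\hat g_N(s')=e^{(s'-s)L_\xi}\hat g_N(s)+\Gamma(s,s')+\int_s^{s'}e^{(s'-u)L_\xi}L_\xi\Gamma(s,u)\,du .
$$
By Proposition \ref{consist} and $\tau|\xi|\le C$, the bound \eqref{source} applies to $G=\Gamma$ and to $G=\tau L_\xi\Gamma$. The initial error is at most $\Lambda a$, by \eqref{init}.

We return to the original time variable $t$, which corresponds to the kinetic time $\alpha t$. Summing over the time steps, the error on the mode $k$ is at most
$$
Ca^{c_1/2}\tau^{-1}\Big(1+|\xi|\int_0^{\alpha t}e^{-\gamma_\xi u}du\Big)\le Ca^{c_1/2-2\kappa}\big(1+\min(t,\alpha)\big).
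$$
There are at most $Ca^{-d\kappa}$ such modes, and $c_1/2-2\kappa-d\kappa/2\ge\kappa$.

Finally, the maps $g_0\mapsto g_N(t)$ and $g_0\mapsto g_\alpha(t)$ commute with translations, and their norms on $L^2_M$ are at most $2$ and $1$. So the modes $|k|>a^{-\kappa}$ contribute at most $Ca^\kappa\|\nabla_xg_0\|_{L^2_M}$. This proves \eqref{mainest} with $c=\kappa$.\qed

\subsection{Open problems}
The natural conjecture is that \eqref{mainest} holds with $c=1$, up to logarithms, for all times and all small $a$. We fall short of it in three respects.

\medskip
{\it Infinite times.} The restriction $t\le N^K$ comes only from Proposition \ref{shadow}. The monotonicity of $Q$ gives a polynomial bound on the shadowing correction, but no decay in the remote past. To remove the restriction along these lines, one would need a quantitative form of the hyperbolicity of $N$ hard spheres.

\medskip
{\it The diffusive range.} The errors of different time steps have been added in absolute value. This is why Corollary \ref{stokes} is limited to a small power of $N$. For incompressible data these errors should largely cancel, and the Stokes-Fourier limit should hold in the whole range of Corollary \ref{acoustic}.

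\medskip
{\it Denser gases.} The length $J$ of a chain is of order $\log N/\log(1/a)$, and our argument needs it to be bounded. This excludes volume fractions which tend to zero more slowly than every power of $N$.

\end{document}
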